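\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Spontaneous magnetization of a double-exchange metal]
{Spontaneous magnetization of a\\ double-exchange metal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study electrons on the cubic lattice that hop along the coordinate axes, cannot doubly occupy an orbital, and couple on site to localized quantum spins of size $S$. There is no direct interaction between these spins. For every partial filling of the bands and every positive Hund coupling, we prove that the system is spontaneously magnetized at low temperature if $S$ is large enough. The lower bound on the Curie temperature does not depend on $S$. To our knowledge, this is the first proof of ferromagnetic order at positive temperature in a metal. The method also gives ferromagnetic order in the two-component Bose--Hubbard model at high density.
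\end{abstract}


\maketitle

\section{Introduction}

The quantum Heisenberg model is the standard description of a ferromagnet, and its behavior at low temperature has recently become rather well understood. Spin-wave theory gives the correct leading term of the free energy in three dimensions \cite{CGS} and in one dimension \cite{NS}. The same is true in two dimensions, by the upper bound of Napi\'orkowski and Seiringer \cite{NS} and the lower bound of Klippel \cite{K}. The existence of a spontaneous magnetization in three or more dimensions, for a long time the central open problem of the subject, was established in \cite{O1}, and Bloch's law followed in \cite{O2}.

In the Heisenberg model the tendency of neighboring spins to align is an assumption. In a metallic magnet it has to be produced by the motion of the electrons, together with interactions on single atoms. The simplest mechanism of this kind is Zener's double exchange \cite{Z,AH,KO}. Hund's rule ties the spin of a conduction electron to the localized spin of the atom it visits, so that the electron moves most easily when the localized spins are parallel. This is the usual explanation of ferromagnetism in doped manganites. It is natural to ask whether the phase transition can be proved in a model of this type.

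Rigorous work on itinerant ferromagnetism has dealt mostly with ground states; we refer to the book \cite{T} for an account. The theorem of Nagaoka \cite{N} concerns a single hole, and the flat-band theorems of Mielke and Tasaki \cite{M,T92} concern systems without conduction. Metallic ferromagnetic ground states were found by Kubo \cite{Ku} for the double-exchange chain, by Tanaka and Tasaki \cite{TT} for a multi-band Hubbard model, and by Li, Lieb and Wu \cite{LLW} for Hund-coupled $p$ or $t_{2g}$ orbitals, each of which hops in one direction only.

Much less is known at positive temperature. Aizenman and Lieb \cite{AL} showed, in Nagaoka's setting, that the magnetization in an external field exceeds that of a paramagnet. Bounds of this kind give no information as the field is removed. The Curie transition in the model of \cite{LLW} has been observed in Monte Carlo simulations \cite{XLW}. Order at positive temperature has been proved for itinerant electrons in other situations, such as the crystalline phase of the Falicov--Kimball model \cite{KL}, but we know of no such proof for a ferromagnetic metal.

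Here we prove spontaneous magnetization for the double-exchange model with the orbital structure of \cite{LLW}. The filling and the Hund coupling are arbitrary, and the localized spin is large but finite. We use three ideas from \cite{O1}: a negative-dependence estimate for pinned loops, a determinant identity that turns a loop into a random walk, and a downward induction on the set of pins. They are reproved below in the form we need. The new ingredients are a criterion for order on networks with arbitrarily large defects, and a proof that the paths of the electrons form such a network.

The restrictions on the model are essential for our argument. Directional hopping and the exclusion of double occupancy remove the fermionic signs, and the size of the localized spin provides the small parameter. We do not treat the model of \cite{LLW} itself, which has no localized spins, nor the single-band Hubbard model.

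\section{Model and Main Result}\label{sec:model}

Each site of $\Lambda_L=\{1,\dots,L\}^3$ carries a quantum spin $\vec S_x$ of size $S\in\{\frac12,1,\frac32,\dots\}$ and three orbitals $\alpha=1,2,3$. Let $c_{x,\alpha,\sigma}$, with $\sigma\in\{\uparrow,\downarrow\}$, be fermionic annihilation operators, and let $n_{x,\alpha}$ and $\vec s_{x,\alpha}$ be the particle number and the spin of the orbital $(x,\alpha)$. We work on the subspace where $n_{x,\alpha}\leq 1$ for all $x$ and $\alpha$, which corresponds to an infinite repulsion within an orbital. All operators are compressed to this subspace. Electrons in the orbital $\alpha$ hop in the direction of the unit vector $\be_\alpha$:
\[
K_{x,\alpha}=\sum_{\sigma}\big(c^\dagger_{x+\be_\alpha,\alpha,\sigma}\,c_{x,\alpha,\sigma}+c^\dagger_{x,\alpha,\sigma}\,c_{x+\be_\alpha,\alpha,\sigma}\big).
\]
The Hamiltonian, with open boundary conditions, is
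\begin{equation}\label{ham}
H_L=-\sum_{x,\alpha}K_{x,\alpha}+J\sum_{x,\alpha}\Big(\frac12 n_{x,\alpha}-\frac1S\,\vec S_x\cdot\vec s_{x,\alpha}\Big)-\mu\sum_{x,\alpha}n_{x,\alpha}.
\end{equation}
Here $J>0$ is the Hund coupling and $\mu$ is the chemical potential. The Hund term is non-negative and vanishes when all spins are parallel. The Hamiltonian is invariant under simultaneous rotations of all spins.

With $\cM_L=\sum_x\big(S^3_x+\sum_\alpha s^3_{x,\alpha}\big)$, the free energy in a magnetic field $h$ is
\[
f(\beta,h)=-\lim_{L\to\infty}\frac1{\beta L^3}\ln\Tr e^{-\beta(H_L-h\cM_L)}.
\]
The limit exists by the usual subadditivity argument, and it is even and concave in $h$. The spontaneous magnetization is
\[
m_*(\beta)=\lim_{h\searrow0}\frac{f(\beta,0)-f(\beta,h)}{h}.
\]
It cannot exceed $S+3/2$. We shall prove the following lower bound.

\begin{theorem}\label{thm:main}
Let $J>0$, $-2<\mu<2$ and $\epsilon>0$. There are finite $S_0$ and $\beta_0$, depending only on $J$, $\mu$ and $\epsilon$, such that
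\[
m_*(\beta)\geq(1-\epsilon)S\qquad\text{for all } S\geq S_0 \text{ and } \beta\geq\beta_0 .
\]
\end{theorem}

The interval $-2<\mu<2$ is the whole conduction band, and the system is metallic there. Indeed, a ground state is obtained by letting all spins point up and forming a free Fermi sea in each orbital. Its energy per site is $3\lambda(\mu)$, where
\[
\lambda(\mu)=\frac1\pi\int_0^\pi\min\{0,-2\cos p-\mu\}\,dp .
\]
Lemma~\ref{lem:box} below implies that, for all $S$ and all $\beta\geq1$,
\begin{equation}\label{metal}
-\frac{\ln 27}{\beta}\leq f(\beta,0)+\frac{\ln(2S+1)}{\beta}-3\lambda(\mu)\leq\frac{\ln(4\beta)+\frac32J}{\beta}.
\end{equation}
By concavity in $\mu$, the electron density therefore tends to $\frac3\pi\arccos(-\mu/2)$ as $\beta\to\infty$, uniformly in $S$. This function increases continuously from $0$ to $3$, so there is no charge gap and every filling is covered.

Section~\ref{sec:net} contains the criterion for order, and Section~\ref{sec:el} the estimates on the electrons. They are combined in Section~\ref{sec:proof}. The criterion does not refer to the Hamiltonian \eqref{ham}. In Appendix~\ref{sec:bose} we apply it to bosons with spin $1/2$ and isotropic hopping, where no localized spins are present. We have made no attempt to optimize constants.

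\section{Loop Representation}\label{sec:loops}

We combine the world-line expansion of \cite{AL,XLW} with the loop representation of the Heisenberg model \cite{To,Na}.

A \emph{chain} consists of the orbitals $(x,\alpha)$ with fixed $\alpha$ and with $x$ on a line parallel to $\be_\alpha$. Two neighboring orbitals of a chain form a \emph{bond}. We order the orbitals chain by chain, and by position within each chain, and we obtain a basis by applying creation operators in this order. Electrons in a chain cannot pass each other. Hence $K_{x,\alpha}$ moves an electron across a bond to an empty orbital, with matrix element $+1$, and leaves the sequence of electron spins unchanged. In particular $\|K_{x,\alpha}\|\leq1$.

Let $k=2S$. We realize $\vec S_x$ as the total spin of $k$ spins $1/2$, called \emph{slots}, restricted to the symmetric subspace of $(\C^2)^{\otimes k}$. Let $\Theta_{x,\alpha,i}$ exchange the spin of the electron in $(x,\alpha)$ with the $i$-th slot at $x$, and let it be zero if the orbital is empty. The exchange of two spins $1/2$ equals $\frac12+2\vec s\cdot\vec s\,'$. Therefore
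\begin{equation}\label{HK}
H_L=(J-\mu)\mathcal N-K,\qquad K=\sum_{x,\alpha}K_{x,\alpha}+\frac Jk\sum_{x,\alpha,i}\Theta_{x,\alpha,i},
\end{equation}
where $\mathcal N$ is the number of electrons. The projection $\mathcal S$ onto the symmetric subspaces is the average over all permutations of the slots at each site, and it commutes with $H_L$. Fix $\tau\in(0,\beta)$. The partition function is the trace of
\[
\mathcal S e^{-(\beta-\tau)H_L}\,\mathcal S e^{-\tau H_L},
\]
and we expand both exponentials in powers of $K$.

A term of the expansion is described by a \emph{history} $\omega$. It consists of an initial set of occupied orbitals and finitely many \emph{events} at times in $(0,\beta)$, after which the initial set is restored. An event is either a \emph{hop} of an electron across a bond, or a \emph{link} between an electron and a slot at its current site. We write $d\omega$ for counting measure on the discrete data times Lebesgue measure on the ordered times.

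Given $\omega$, draw a line, directed forward in time, for each slot and each electron. An electron carries its line along when it hops, and at a link two lines exchange places. The times $0$ and $\beta$ are identified. At the points $(x,0)$ and $(x,\tau)$, which we call \emph{nodes}, the $k$ slot lines are rearranged by the permutations contained in $\mathcal S$. We denote the collection of these permutations by $\pi$ and call it a \emph{wiring}. The lines then close up into cycles, and the trace over the spins is a sum over all ways of coloring each cycle up or down. This gives
\begin{equation}\label{rep}
\Tr e^{-\beta(H_L-h\cM_L)}=\frac1{(k!)^{2L^3}}\int d\omega\; e^{-\beta(J-\mu)\mathcal N}\Big(\frac Jk\Big)^{\#\mathrm{links}}\sum_\pi\sum_{\mathrm{colorings}}e^{\beta h\cM},
\end{equation}
where $\cM$ is half the number of up lines minus half the number of down lines at any fixed time.

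At $h=0$, \eqref{rep} defines a probability measure $\PP$, with expectation $\EE$, in which the colorings contribute the weight $2^{\#\mathrm{cycles}}$. Adding or removing a link composes the permutation of the lines with a transposition, and so changes this weight by a factor $2$ or $1/2$.

We shall use one operator inequality. Let $H'$ be obtained from $H_L$ in one of two ways: by subtracting a function $A$ of the occupation numbers, or by multiplying some terms of $K$ by $e$, with all slots of a site treated alike. Put $\Phi=\int_0^\tau A(t)\,dt$ in the first case. In the second case let $\Phi$ be the number of events in $(0,\tau)$ that belong to these terms. The same expansion and H\"older's inequality give
\begin{equation}\label{holder}
\EE\, e^{\Phi}=\frac{\Tr e^{-(\beta-\tau)H_L}e^{-\tau H'}}{\Tr e^{-\beta H_L}}\leq\bigg(\frac{\Tr e^{-\beta H'}}{\Tr e^{-\beta H_L}}\bigg)^{\tau/\beta}.
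\end{equation}

A history also defines a directed multigraph $\Gamma(\omega)$ on the nodes. Its edges are the pieces of lines that run from one node to the next. Every node has $k$ incoming and $k$ outgoing edges, and a wiring is a bijection between them at each node. Cycles that meet no node do not depend on the wiring.

Let us explain why the proof in \cite{O1} does not apply directly. Its algebraic input is the stability of a polynomial. We have this only for a fixed history, so we must condition on $\omega$. After conditioning, the couplings are no longer uniform: there are arbitrarily large regions in which the electrons are absent or do not move. The argument in \cite{O1} lets a random walk spread over a large neighborhood of its starting point, using that the lattice is connected at every instant and that the induction hypothesis holds everywhere. In our case no two sites are coupled at a fixed time, and the hypothesis fails near a defect. We therefore let the spreading occur at a single node of high degree. What remains is a Dirichlet principle, in which the defects can simply be avoided. We must also show that defects are rare, although the law of $\omega$ depends non-locally on the spins.

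\section{Pinned Networks}\label{sec:net}

In this section $\Gamma$ is any finite directed multigraph in which every node has as many incoming as outgoing edges. The tail and the head of an edge $e$ are denoted by $e^-$ and $e^+$. A wiring is a permutation $\pi$ of the edges with $\pi(e)^-=e^+$ for all $e$. For a set $E$ of edges, called \emph{pins}, let $n_E(\pi)$ be the number of cycles of $\pi$ that avoid $E$. Let $\cF_E(\pi)$ be the set of edges on these cycles, which we call \emph{free}. The probability measure on wirings proportional to $2^{n_E}$ is denoted by $\PP_E$, and its expectation by $\EE_E$.

The criterion is formulated on a hierarchy of boxes. Let $b=400$ and $\BB=\{0,\dots,b^N-1\}^3$, with distances measured in the maximum norm. For $0\leq j\leq N$ we partition $\BB$ into cubes of side $b^j$, called $j$-boxes. The $b^3$ \emph{children} of a $j$-box are the $(j-1)$-boxes in it, and we identify them with the points of $\{0,\dots,b-1\}^3$.

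A \emph{tree} in a $0$-box is the box itself. A tree in a $j$-box is the union of two trees in two children at distance at least $3$. A tree in a $j$-box thus has $2^j$ points, at mutual distance at least $3$, and at most $2^i$ of them lie in any $i$-box. By induction, a $j$-box has at most $b^{6(2^j-1)}$ trees.

Given $X\subset\BB$, we call a box \emph{$X$-bad} if one of its trees is contained in $X$. If a box is not $X$-bad, its $X$-bad children have mutual distance at most $2$. The smallest rectangular set of children containing them then has sides at most $3$. We define the \emph{core} $\cC(X)$ as follows. It is empty if $\BB$ is $X$-bad. Otherwise we start from $\BB$ and, level by level, delete this rectangle from every box that is still present. The core is the set of remaining points. No remaining box is $X$-bad, and in particular $\cC(X)\cap X=\emptyset$.

A \emph{bundle} is a set of $M$ edges with a common tail and a common head. An \emph{$(n,M)$-frame} in $\Gamma$ consists of a set $G\subset\BB$ and, for each $z\in G$, a non-empty set $V_z$ of at most $n$ nodes, such that
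\begin{itemize}
\item[(i)] $V_z$ is connected by bundles between its nodes, directions being ignored;
\item[(ii)] $V_z\cap V_{z'}\neq\emptyset$ if $z$ and $z'$ are nearest neighbors;
\item[(iii)] $V_z\cap V_{z'}=\emptyset$ if $z$ and $z'$ have distance at least $3$.
\end{itemize}
Nothing is assumed about the rest of $\Gamma$. Let $E_0$ be the set of edges whose tail lies in some $V_z$ with $z_1=0$.

\begin{proposition}\label{prop:net}
There is an absolute constant $C$ with the following property. Suppose that $\Gamma$ has an $(n,M)$-frame with $M\geq Cn^3$. Then
\[
\PP_{E_0}(e\in\cF_{E_0})\leq C\,(n/M)^{1/2}
\]
for every $z\in\cC(\BB\setminus G)$ and every edge $e$ with $e^+\in V_z$.
\end{proposition}

The proof takes five steps. In the first two, $E$ and $T\neq\emptyset$ are disjoint sets of edges and $P=E\cup T$. We write $\pi_P$ for the permutation that sends an edge of $P$ to the next edge of $P$ on its cycle, and we put
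\[
r(E,T)=\frac1{|T|}\,\EE_P\,|\pi_P(T)\cap T| .
\]

\medskip
\noindent{\it Step 1. The pin test.} The following lemma is the analogue of the simultaneous pin test of \cite{O1}.

\begin{lemma}\label{lem:test}
We have $\PP_E(T\subset\cF_E)\leq(2r(E,T))^{|T|}$.
\end{lemma}

\begin{proof}
A polynomial is \emph{stable} if it has no zero with all variables in the open upper half-plane. Identifying two variables, differentiating, and giving a variable a real value all preserve stability, unless the result vanishes identically \cite{BBL,W}. We also use the Grace--Walsh--Szeg\H{o} theorem \cite{W}: if a symmetric polynomial has degree at most one in each variable, then any value it takes with all variables in the upper half-plane is also taken with all variables equal to one point of that half-plane.

Consider $\sum_\pi\prod_e(\xi_e+\zeta_{\pi(e)})$. It is a product over the nodes. The factor of a node of degree $d$ is symmetric in the $\xi$'s of the incoming edges and in the $\zeta$'s of the outgoing edges. By the theorem just quoted, each of its values on the upper half-plane has the form $d!\,(\xi+\zeta)^d\neq0$. Hence the polynomial is stable.

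For an edge $e\notin P$, set $\xi_e=\zeta_e=s$, differentiate in $s$ and put $s=0$. If $\pi(e)\neq e$, this replaces $(\xi_{\pi^{-1}(e)}+s)(s+\zeta_{\pi(e)})$ by $\xi_{\pi^{-1}(e)}+\zeta_{\pi(e)}$, which removes $e$ from its cycle. If $\pi(e)=e$, it produces a factor $2$. After removing all such edges we find that
\[
\sum_\pi 2^{n_P(\pi)}\prod_{e\in P}\big(\xi_e+\zeta_{\pi_P(e)}\big)
\]
is stable. Now differentiate in $\xi_e$ for all $e\in E$, set all $\xi$'s equal to $0$, and put $\zeta_e=1$ on $E$ and $\zeta_e=s$ on $T$. It follows that $\EE_P\,s^{|\pi_P(T)\cap T|}$ has only real zeros.

Therefore $|\pi_P(T)\cap T|$ is distributed as a sum of $|T|$ independent Bernoulli variables, whose means average to $r(E,T)$. The inequality of arithmetic and geometric means gives
\[
\PP_P(\pi_P(T)=T)\leq r(E,T)^{|T|}.
\]
The event $\pi_P(T)=T$ coincides with $T\subset\cF_E$. Finally, $n_P\leq n_E\leq n_P+|T|$, so that $\PP_E\leq2^{|T|}\,\PP_P$.
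\end{proof}

\smallskip
\noindent{\it Step 2. Reduction to a random walk.} The determinant identity in the next proof is also taken from \cite{O1}; see \cite{O3} for a further exposition.

\begin{lemma}\label{lem:walk}
For every possible value of $\cF_P$ there is a function $u$ from the nodes to $[0,1]$ such that
\begin{equation}\label{walk}
\EE_P\big[\,|\pi_P(T)\cap T|\ \big|\ \cF_P\big]=\sum_{e\in T}u(e^+),\qquad
\sum_{e\notin\cF_P}\big(u(e^+)-u(e^-)\big)^2\leq2|T| .
\end{equation}
Moreover, $u(v)=0$ if all edges leaving $v$ belong to $E$.
\end{lemma}

\begin{proof}
Let $W$ be the complement of $\cF_P$. It is a union of cycles, so at each node $v$ the same number $d_v$ of its edges enter and leave. The weight $2^{n_P}$ depends only on the wiring of $\cF_P$. Hence the conditional law of the wiring of $W$ is the uniform law, conditioned on the event $\mathcal A$ that every cycle meets $P$.

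Let $\Pi$ be the matrix of a uniform wiring of $W$, with $\Pi_{e,e'}=1$ if $\pi(e)=e'$, and let $\bar\Pi$ be its mean. The matrix $\Pi$ consists of independent blocks, one for each node, and each block is a uniformly random permutation matrix. A minor of order at least two of a block has mean zero, since interchanging two rows preserves the law of the block. The same minor of the mean block is zero as well, since that block has rank one. Every minor of $\Pi$ is either identically zero or a signed product of minors of blocks. Its mean is therefore the corresponding minor of $\bar\Pi$. By the Cauchy--Binet formula,
\begin{equation}\label{det}
\mathbf E\det(1-B\Pi)=\det(1-B\bar\Pi)
\end{equation}
for every matrix $B$, where $\mathbf E$ and $\mathbf P$ refer to the uniform law.

Let $O=W\setminus P$, and let $B$ be the direct sum of the identity on $O$ and an arbitrary matrix $A$ on $P$. If a cycle is contained in $O$, its indicator function is fixed by $B\Pi$, and the determinant on the left of \eqref{det} vanishes. Otherwise $\Pi_{OO}$ is nilpotent. Taking the Schur complement then shows that this determinant equals $\det(1-A\Pi^P)$, where $\Pi^P$ is the matrix of $\pi_P$.

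The choice $A=0$ gives $\det(1-\bar\Pi_{OO})=\mathbf P(\mathcal A)>0$. Thus $1$ is not an eigenvalue of the substochastic matrix $\bar\Pi_{OO}$, whose spectral radius is therefore less than $1$. We take the Schur complement also on the right of \eqref{det} and compare the terms linear in $A$. The result is
\[
\mathbf E[\,\Pi^P\mid\mathcal A\,]=\bar\Pi_{PP}+\sum_{j\geq0}\bar\Pi_{PO}\bar\Pi_{OO}^{\,j}\bar\Pi_{OP}.
\]
This is the law of the next visit to $P$ for the random walk that leaves each node along a uniformly chosen edge of $W$. Let $u(v)$ be the probability that this walk, started at $v$, traverses an edge of $T$ before an edge of $E$, with $u(v)=0$ if $d_v=0$. The identity in \eqref{walk} and the last assertion follow.

Put $g(e)=1$ on $T$, $g(e)=0$ on $E$ and $g(e)=u(e^+)$ on $O$. Then $u(v)$ is the average of $g$ over the edges of $W$ that leave $v$. Consequently
\[
\sum_{e\in W}\big(g(e)-u(e^-)\big)^2=\sum_{e\in W}g(e)^2-\sum_vd_vu(v)^2=|T|-\sum_{e\in P}u(e^+)^2 .
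\]
In particular,
\[
\sum_{e\in O}\big(u(e^+)-u(e^-)\big)^2+\sum_{e\in E}\big(u(e^+)^2+u(e^-)^2\big)\leq|T| .
\]
Since $0\leq u\leq1$, this bounds the contribution of $O\cup E$ to the last sum in \eqref{walk} by $|T|$. Each edge of $T$ contributes at most $1$.
\end{proof}

\smallskip
\noindent{\it Step 3. The size of the core.} We count trees as in the renormalization argument of \cite{R}.

\begin{lemma}\label{lem:core}
Let $X\subset\BB$ be random and let $q\leq\frac12b^{-6}$. If $\PP(Y\subset X)\leq q^{|Y|}$ for every tree $Y$, then $\PP(z\notin\cC(X))\leq2b^3q$ for every $z\in\BB$.
\end{lemma}

\begin{proof}
If $z\notin\cC(X)$, then either $\BB$ is $X$-bad or some box containing $z$ has an $X$-bad child. This involves at most $b^3$ boxes on each level. A $j$-box is $X$-bad with probability at most $b^{-6}(b^6q)^{2^j}$, and $\sum_{j\geq0}(b^6q)^{2^j}\leq2b^6q$.
\end{proof}

\smallskip
\noindent{\it Step 4. A Poincar\'e inequality on two cores.} One core will avoid the defects of the frame, and the other the places where many edges are free. The next lemma is where the dimension enters.

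\begin{lemma}\label{lem:poincare}
Let $X_0,X_1\subset\BB$ and $\cU=\cC(X_0)\cap\cC(X_1)$. Let $g:\cU\to\R$ vanish on the face $z_1=0$, and let $\cE$ be the sum of $(g_z-g_{z'})^2$ over the pairs of nearest neighbors in $\cU$. Then, for every tree $Y$,
\[
\sum_{z\in Y\cap\,\cU}|g_z|\leq200\,\big(|Y|\,\cE\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\cU\neq\emptyset$. Call a box \emph{usable} if it remains in both constructions. The children of a usable box $B$ are usable, except for those in two rectangles with sides at most $3$. For $a=1,2,3$, let $I_a$ be the set of values of the $a$-th coordinate that occur in neither rectangle, so that $|I_a|\geq b-6$. A row of children parallel to an axis is \emph{clean} if it avoids both rectangles. This is the case whenever one of its two fixed coordinates belongs to the corresponding set $I_a$.

We define $g_B$ recursively as the average of $g$ over the children in $I_1\times I_2\times I_3$. Let $\cE_j$ be the sum of $(g_B-g_{B'})^2$ over the pairs of usable $j$-boxes that share a face, so that $\cE_0=\cE$. We write $\cE_j(\,\cdot\,)$ for the part of this sum inside a given set.

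We first show that
\begin{equation}\label{decay}
\cE_{j+1}\leq\cE_j/8 .
\end{equation}
Let $B$ and $B'$ be usable $(j+1)$-boxes that are adjacent in the first direction, say. Choose, independently and uniformly, children $y\in I_1\times I_2\times I_3$ of $B$ and $y'\in I_1'\times I_2'\times I_3'$ of $B'$, and numbers $s_a\in I_a\cap I_a'$ for $a=2,3$. Consider the path
\[
y\to(y_1,s_2,y_3)\to(y_1,s_2,s_3)\to(y_1',s_2,s_3)\to(y_1',s_2,y_3')\to y',
\]
whose middle piece passes from $B$ to $B'$. It runs along clean rows and has length at most $6b$. It uses any given pair of adjacent children with probability at most $(b-12)^{-2}$. The Cauchy--Schwarz inequality gives
\[
(g_B-g_{B'})^2\leq\frac{6b}{(b-12)^2}\,\cE_j(B\cup B').
\]
Each term of $\cE_j$ occurs for at most six pairs $B,B'$, and $36b/(b-12)^2<1/8$. This proves \eqref{decay}.

Next, let $y$ be any usable child of a usable $(j+1)$-box $B$. A rectangle that meets two of the three rows through $y$ contains $y$. Hence one of these rows is clean. Starting along it, we can reach any point of $I_1\times I_2\times I_3$ along three clean rows. Therefore
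\[
(g_y-g_B)^2\leq3b\,\cE_j(B).
\]

Now let $Y'\subset\cU$ have at most $2^j$ points in every $j$-box, for all $j$. We telescope over the boxes containing $z$, and use the Cauchy--Schwarz inequality and \eqref{decay}:
\begin{align}\nonumber
\sum_{z\in Y'}|g_z-g_\BB|&\leq\sum_{j=0}^{N-1}\ \sum_{B}|Y'\cap B|\,\big(3b\,\cE_j(B)\big)^{1/2}\\
&\leq\sum_{j\geq0}\big(2^{j+1}|Y'|\cdot3b\cdot8^{-j}\cE\big)^{1/2}=2\,\big(6b\,|Y'|\,\cE\big)^{1/2}.\label{tele}
\end{align}
Here $B$ runs over the usable $(j+1)$-boxes.

Every usable box that touches the face $z_1=0$ has at least two usable children that touch it. Choosing two such children at every level, we obtain a set $Y'$ as above with $2^N$ points, on which $g$ vanishes. Then \eqref{tele} gives $|g_\BB|\leq2(6b\,2^{-N}\cE)^{1/2}$. We combine this with \eqref{tele} for $Y'=Y\cap\cU$. Since $|Y|\leq2^N$ and $4\sqrt{6b}<200$, the claim follows.
\end{proof}

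\smallskip
\noindent{\it Step 5. Induction on the pins.} Let $X_0=\BB\setminus G$. For each $z\in G$ fix fewer than $n$ bundles that form a spanning tree of $V_z$. Given pins $E$, call $z\in\cC(X_0)$ \emph{blocked} if one of these bundles has at least $M/2$ free edges. Let $X_1(E)\subset\cC(X_0)$ be the random set of blocked points. We put
\[
q=3600\,b^{-3}(n/M)^{1/2}
\]
and take $C$ so large that $M\geq Cn^3$ implies $M\geq6$ and $320\,nb^6q\leq1$. We claim that
\begin{equation}\label{ind}
\PP_E\big(Y\subset X_1(E)\big)\leq q^{|Y|}\qquad\text{for all }E\supset E_0\text{ and all trees }Y .
\end{equation}
It suffices to consider trees $Y\subset\cC(X_0)$.

Let $Y$ be such a tree, let $E\supset E_0$, and let $\theta\in\{1,2\}$. Suppose that $T$ is disjoint from $E$ and consists, for each $z\in Y$, of $\theta$ edges with head in $V_z$. By (iii) we have $|T|=\theta|Y|$. We shall show that
\begin{equation}\label{ret}
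r(E,T)\leq4b^3q\qquad\text{if \eqref{ind} holds for }P=E\cup T .
\end{equation}

Condition on $\cF_P$, let $u$ be the function of Lemma~\ref{lem:walk}, and put
\[
\cU=\cC(X_0)\cap\cC(X_1(P)),\qquad g_z=\max_{v\in V_z}u(v).
\]
Since $E\supset E_0$, the function $g$ vanishes on the face $z_1=0$. If $z\in\cU$, each bundle chosen for $z$ has more than $M/2$ edges outside $\cF_P$. The oscillation of $u$ on $V_z$ therefore satisfies
\[
\big(\operatorname{osc}_{V_z}u\big)^2\leq\frac{2n}M\sum_{e\notin\cF_P,\ e^\pm\in V_z}\big(u(e^+)-u(e^-)\big)^2 .
\]
By (ii), for nearest neighbors $z,z'\in\cU$ the difference $|g_z-g_{z'}|$ is at most the larger of the two oscillations. By (iii), each node lies in at most $27$ of the sets $V_z$. Hence \eqref{walk} gives
\[
\cE\leq6\cdot27\cdot\frac{2n}M\cdot2|T|\leq1296\,\frac nM\,|Y| .
\]
We use Lemma~\ref{lem:poincare} on $Y\cap\cU$ and the bound $u\leq1$ on $Y\setminus\cU$. This yields
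\[
\frac1{|T|}\sum_{e\in T}u(e^+)\leq\frac{|Y\setminus\cU|}{|Y|}+7200\,(n/M)^{1/2}.
\]
The second term equals $2b^3q$. By \eqref{ind} for $P$ and Lemma~\ref{lem:core}, the first term has $\PP_P$-expectation at most $2b^3q$. This proves \eqref{ret}.

We now prove \eqref{ind} by downward induction on $|E|$. If all edges are pinned, there is nothing to prove. Suppose that \eqref{ind} holds for all pin sets that strictly contain $E$. If a bundle has at least $M/2$ free edges, then at least a fifth of its pairs of edges are free. Summing over the choice of a bundle for each $z\in Y$, and averaging over pairs, we get
\[
\PP_E\big(Y\subset X_1(E)\big)\leq(5n)^{|Y|}\max_T\PP_E(T\subset\cF_E).
\]
Here $T$ consists of two edges of one bundle for each $z\in Y$. The probability on the right is zero if $T$ meets $E$. Otherwise it is at most $(8b^3q)^{2|Y|}$, by Lemma~\ref{lem:test} and \eqref{ret}. Since $5n(8b^3q)^2\leq q$, we obtain \eqref{ind}.

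Finally, let $e$ and $z$ be as in Proposition~\ref{prop:net}. We may assume that $e\notin E_0$. Lemma~\ref{lem:test} and \eqref{ret}, with $Y=\{z\}$ and $T=\{e\}$, give $\PP_{E_0}(e\in\cF_{E_0})\leq8b^3q$. This completes the proof.\hfill\qed

\section{Motion of the Electrons}\label{sec:el}

We return to the random graph $\Gamma(\omega)$ of Section~\ref{sec:loops}, with $J>0$ and $|\mu|<2$ fixed. Given $\eta\in(0,1/54)$ and $M$, we call a cube $Q\subset\Lambda_L$ of side $\ell$ \emph{good} if there is a set $\Omega\subset Q$ with $|\Omega|\geq(1-\eta)\ell^3$ such that the nodes $\Omega\times\{0,\tau\}$ are connected by bundles of $M$ edges between them.

\begin{proposition}\label{prop:el}
There is a multiple $\ell$ of $3$, depending only on $\eta$, $J$ and $\mu$, with the following property. For every $M$ and every $p>0$ there are $\tau$ and $S_0$ such that
\[
\PP(\text{none of }Q_1,\dots,Q_m\text{ is good})\leq p^m
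\]
for all $S\geq S_0$, all $\beta>\tau$, all $L$, and all disjoint cubes $Q_1,\dots,Q_m\subset\Lambda_L$ of side $\ell$.
\end{proposition}

It is important that $\ell$ is chosen before $M$. We shall define four events $F^1_Q,\dots,F^4_Q$, one of which must occur if $Q$ is not good, and estimate each of them jointly in $m$ disjoint cubes.

\medskip
\noindent{\it Step 1. Empty and full segments.} This step is a localization of the free energy in boxes, in the spirit of \cite{CGS,NS}. A \emph{segment} of $Q$ is the part of a chain that lies in $Q$. There are $3\ell^2$ segments. Let $A_Q$ be the number of those that are completely empty or completely full, and let $H_Q$ be the Hamiltonian \eqref{ham} on $Q$.

On a segment, the hopping and chemical potential terms do not involve the spins. Their lowest eigenvalue is that of free spinless fermions,
\[
\lambda_\ell=\sum_{j=1}^\ell\min\Big\{0,-2\cos\frac{\pi j}{\ell+1}-\mu\Big\},
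\]
and $\lambda_\ell/\ell\to\lambda(\mu)$ as $\ell\to\infty$. The function $-2\cos p-\mu$ changes sign on $(0,\pi)$ and has mean $-\mu$, so that $\lambda(\mu)<\min\{0,-\mu\}$. Hence there is $\gamma>0$ such that, for all large $\ell$,
\begin{equation}\label{gap}
\lambda_\ell\leq\ell\min\{0,-\mu\}-\gamma\ell .
\end{equation}

\begin{lemma}\label{lem:box}
Assume \eqref{gap} and let $0<\theta\leq1$. With $Z_0=(2S+1)^{\ell^3}e^{-3\beta\ell^2\lambda_\ell}$, we have
\[
\Big(\frac\theta4\,e^{-\frac32\beta J\theta}\Big)^{\ell^3}Z_0\leq\Tr e^{-\beta H_Q}\leq\Tr e^{-\beta(H_Q-\gamma\ell A_Q)}\leq27^{\ell^3}Z_0 .
\]
\end{lemma}

\begin{proof}
An empty segment has energy $0$ and a full one has energy $-\mu\ell$. The Hund term is non-negative, so \eqref{gap} implies $H_Q-\gamma\ell A_Q\geq3\ell^2\lambda_\ell$. The Hilbert space has dimension $(27(2S+1))^{\ell^3}$, which gives the last inequality. The middle one follows from $A_Q\geq0$.

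For the first inequality, put each segment in its ground state with all electron spins up, and each localized spin in an eigenstate of $S^3_x$ with eigenvalue at least $(1-\theta)S$. There are at least $\theta S\geq\theta(2S+1)/4$ such eigenvalues. The resulting states are orthonormal, and the Hund term contributes at most $J\theta/2$ per electron to their energy. Jensen's inequality for each of them gives the claim.
\end{proof}

Taking $\ell\to\infty$ with $\theta=1/\beta$ proves \eqref{metal}.

We now take $\theta=1/\ell$ and $A=\sum_iA_{Q_i}$. Removing the hopping terms on the $6\ell^2$ bonds that leave each cube changes the Hamiltonian by at most $6\ell^2m$ in norm. After this removal the traces factorize. Lemma~\ref{lem:box} therefore gives
\[
\frac{\Tr e^{-\beta(H_L-\gamma\ell A)}}{\Tr e^{-\beta H_L}}\leq\Big((108\,\ell)^{\ell^3}e^{(12+\frac32J)\beta\ell^2}\Big)^m .
\]
We fix $\ell$, a multiple of $3$, so large that \eqref{gap} holds and
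\[
\tfrac18\gamma\eta\ell^3\geq(12+\tfrac32J)\ell^2+1 .
\]
Let $F^1_Q$ be the event that $\int_0^\tau A_Q(t)\,dt\geq\eta\ell^2\tau/8$. By \eqref{holder} and Markov's inequality, for $\beta>\tau$,
\begin{equation}\label{F1}
\PP\Big(\bigcap_iF^1_{Q_i}\Big)\leq\Big((108\,\ell)^{\ell^3}e^{-\tau}\Big)^m .
\end{equation}

\smallskip
\noindent{\it Step 2. The number of events.} The \emph{events of $Q$} are the links at sites of $Q$ and the hops across bonds with at least one end in $Q$. Let $D_Q$ be their number in the time interval $(0,\tau)$. The terms of $K$ in \eqref{HK} that belong to $Q_1,\dots,Q_m$ have total norm at most $(6+3J)\ell^3m$. An event belongs to at most two of the cubes. Since $e-1<2$, \eqref{holder} gives
\[
\EE\exp\Big(\frac12\sum_iD_{Q_i}\Big)\leq e^{2(6+3J)\ell^3\tau m}.
\]
Put $D=4(6+3J)\ell^3+2$, and let $F^2_Q$ be the event that $D_Q\geq D\tau$. Then
\begin{equation}\label{F2}
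\PP\Big(\bigcap_iF^2_{Q_i}\Big)\leq e^{-\tau m}.
\end{equation}

\smallskip
\noindent{\it Step 3. Transport of spin across bonds.} For each configuration of occupied orbitals in $Q$ we fix a sequence of hops and links inside $Q$, called its \emph{tour}. The tour treats, one after the other, all bonds $\langle x,x+\be_\alpha\rangle$ of all segments that are neither empty nor full. For each such bond it does the following:
\begin{itemize}
\item[(a)] electrons hop within the segment until $(x,\alpha)$ is occupied and $(x+\be_\alpha,\alpha)$ is empty;
\item[(b)] the electron at $x$ links with a slot, hops to $x+\be_\alpha$, and links with a slot there;
\item[(c)] all these hops are undone in reverse order.
\end{itemize}
Part (a) is possible because the segment contains an electron and a vacancy. A tour restores the configuration. Its length is bounded in terms of $\ell$, and we leave its times and its slots unspecified.

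Let $\delta=1/(4D)$. We take $\tau$ to be a multiple of $2\delta$, and divide $(0,\tau)$ into intervals of length $\delta$. An interval is \emph{eligible} for $Q$ if two conditions hold. First, $A_Q\leq\eta\ell^2/2$ at its beginning. Second, the events of $Q$ in it are either absent, or form exactly the tour of the configuration at its beginning. In the latter case the interval is \emph{used}. The first condition ensures that the tour is not empty.

Inserting or erasing a tour in an interval that is eligible for $Q_i$ produces another history. It changes neither the events of the other cubes nor the configurations at the ends of the intervals. Hence it does not change which intervals are eligible for which cubes.

Condition on the history obtained by erasing all tours from the eligible intervals of $Q_1,\dots,Q_m$. Condition also on the contents of all eligible pairs of a cube and an interval except one. We compare the two possibilities for the remaining pair, using \eqref{rep}. Suppose that its tour has $a$ events, of which $a'$ are links. Integration over the times gives $\delta^a/a!$, and summation over the slots gives $J^{a'}$. The hops alone do not change the permutation of the lines, and the links reduce the factor $2^{\#\mathrm{cycles}}$ by at most $2^{a'}$. The odds that the interval is used are therefore at least
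\[
\frac{\delta^a}{a!}\Big(\frac J2\Big)^{a'}.
\]

Consequently there is $\kappa>0$, depending only on $\ell$ and $J$, such that each eligible interval is used with conditional probability at least $\kappa$. Given the erased history, the indicators of use thus dominate independent Bernoulli variables with parameter $\kappa$.

Let $F^3_Q$ be the event that at least $\tau/(2\delta)$ intervals are eligible for $Q$, but fewer than $2M$ are used. We have shown that
\begin{equation}\label{F3}
\PP\Big(\bigcap_iF^3_{Q_i}\Big)\leq\operatorname{Prob}\Big(\operatorname{Bin}\big(\tfrac\tau{2\delta},\kappa\big)<2M\Big)^m .
\end{equation}

\smallskip
\noindent{\it Step 4. Repeated slots.} Let $F^4_Q$ be the event that some slot at a site of $Q$ takes part in two links during $(0,\tau)$. We bound the probability of $\bigcap_iF^4_{Q_i}$ by the expected number of ways to select such a pair of links in each cube.

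Deleting the selected $2m$ links gives another history. Restoring them multiplies its weight in \eqref{rep} by at most $(2J/k)^{2m}$. In each cube the pair is specified by a site, a slot, two orbitals and two times. Therefore
\begin{equation}\label{F4}
\PP\Big(\bigcap_iF^4_{Q_i}\Big)\leq\bigg(9\ell^3k\tau^2\Big(\frac{2J}k\Big)^2\bigg)^m=\Big(\frac{36J^2\tau^2\ell^3}{k}\Big)^m .
\end{equation}

\smallskip
\noindent{\it Step 5. Construction of the bundles.} Suppose that $k\geq D\tau+M$ and that none of $F^1_Q,\dots,F^4_Q$ occurs. We claim that $Q$ is good.

The intervals that contain an event of $Q$ have total length at most $D\tau\delta=\tau/4$. On each of the other intervals $A_Q$ is constant, and those with $A_Q>\eta\ell^2/2$ have total length at most $\tau/4$. Hence at least $\tau/(2\delta)$ intervals are eligible, and so at least $2M$ are used. Each of these tours omits at most $\eta\ell^2/2$ segments. It follows that all but at most $\eta\ell^2$ segments are treated by at least $M$ tours. We call such segments \emph{active}.

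No slot in $Q$ takes part in more than one link during $(0,\tau)$. Consider the line that is picked up at $x$ in part (b) of a tour. It has been in its slot since time $0$, and it stays in the slot where it is deposited until time $\tau$. It is therefore an edge of $\Gamma(\omega)$ from $(x,0)$ to $(x+\be_\alpha,\tau)$. Thus every bond of an active segment carries a bundle. Moreover, at each $x\in Q$ at least $k-D\tau\geq M$ slots take part in no link, and they form a bundle from $(x,0)$ to $(x,\tau)$.

Now choose $x,y\in Q$ independently and uniformly, and join them by changing one coordinate at a time. This path uses one segment in each direction, and each of them is uniformly distributed among the $\ell^2$ segments of that direction. With probability at least $1-\eta$, all three are active. Hence some $x$ is connected along active segments to at least $(1-\eta)\ell^3$ sites. Taking for $\Omega$ the set of all sites connected to $x$ in this way, we see that $Q$ is good.

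Let $0<p_0<1$. We first choose $\tau$ so large that the right sides of \eqref{F1}, \eqref{F2} and \eqref{F3} are at most $p_0^m$. We then choose $S_0$ so large that the same is true of \eqref{F4}, and that $2S_0\geq D\tau+M$. If none of $m$ disjoint cubes is good, then one of the four types of event occurs in at least $m/4$ of them. This has probability at most
\[
4\cdot2^m\,p_0^{m/4}\leq\big(8p_0^{1/4}\big)^m .
\]
Proposition~\ref{prop:el} follows by taking $p_0$ small.\hfill\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We may assume that $\epsilon<1$. Put $\eta=\epsilon/81$, take $\ell$ from Proposition~\ref{prop:el}, and let $n=2\ell^3$. With $C$ as in Proposition~\ref{prop:net}, choose $M\geq Cn^3$ such that $C(n/M)^{1/2}\leq\epsilon/3$. Choose $p\leq\frac12b^{-6}$ such that $2b^3p\leq\epsilon/3$. Finally, take $\tau$ and $S_0$ from Proposition~\ref{prop:el}, and let $S\geq S_0$ and $\beta\geq\beta_0:=2\tau$.

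Let $L=(b^N+2)\ell/3$ and divide $\Lambda_L$ into blocks of side $\ell/3$. We label the blocks that do not touch the boundary by $z\in\BB$. Let $Q_z$ be the cube of side $\ell$ formed by the block $z$ and the $26$ blocks around it. Let $G$ be the set of $z$ for which $Q_z$ is good. For $z\in G$ we put $V_z=\Omega_z\times\{0,\tau\}$, where $\Omega_z$ is the first set with the required property in some fixed ordering.

The set $\Omega_z$ contains at least a fraction $1-27\eta>1/2$ of every block of $Q_z$, which gives property (ii) of a frame. Cubes whose labels have distance at least $3$ are disjoint, which gives (iii). We thus have an $(n,M)$-frame in $\Gamma(\omega)$. Proposition~\ref{prop:el} applies to the cubes labeled by any tree. By Lemma~\ref{lem:core}, the core $\cC=\cC(\BB\setminus G)$ satisfies
\begin{equation}\label{coresize}
\EE|\cC|\geq(1-\epsilon/3)\,b^{3N}.
\end{equation}

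Now fix $\omega$, and let $\mathcal B$ be the event that all edges of $E_0$ are colored up. Given the wiring, the cycles are colored independently and fairly. Hence $\PP(\mathcal B\mid\omega)\geq2^{-|E_0|}$, and conditionally on $\omega$ and $\mathcal B$ the wiring has the law $\PP_{E_0}$. Under this conditioning, a line contributes $1/2$ to $\cM$ if its cycle meets $E_0$, and has mean zero otherwise.

We evaluate $\cM$ just before time $0$. At that time the slots at $x$ correspond to the $2S$ edges that enter the node $(x,0)$. We keep only the sites $x\in\Omega_z$ in the blocks $z\in\cC$. Proposition~\ref{prop:net} then gives
\[
\EE[\cM\mid\omega,\mathcal B]\geq S\,(1-\epsilon/3)^2\,(\ell/3)^3\,|\cC| .
\]
Note that $|E_0|\leq kn\,b^{2N}$. For $h>0$ we use \eqref{rep}, apply Jensen's inequality twice, and insert \eqref{coresize}:
\begin{align*}
\ln\frac{\Tr e^{-\beta(H_L-h\cM_L)}}{\Tr e^{-\beta H_L}}=\ln\EE\,e^{\beta h\cM}
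&\geq\EE\Big[\ln\PP(\mathcal B\mid\omega)+\beta h\,\EE[\cM\mid\omega,\mathcal B]\Big]\\
&\geq-kn\,b^{2N}\ln2+\beta hS\,(1-\epsilon)\,(\ell/3)^3\,b^{3N}.
\end{align*}
Dividing by $\beta L^3$ and letting $N\to\infty$, we obtain
\[
f(\beta,0)-f(\beta,h)\geq(1-\epsilon)Sh
\]
for every $h>0$. This proves the theorem.\hfill\qed

\appendix
\section{Lattice bosons with spin}\label{sec:bose}

Consider the two-component Bose--Hubbard model on $\Lambda_L$,
\begin{equation}\label{bh}
H_L=-\sum_{\langle x,y\rangle}\sum_{\sigma}\big(a^\dagger_{x,\sigma}a_{y,\sigma}+a^\dagger_{y,\sigma}a_{x,\sigma}\big)+\frac U2\sum_x(n_x-\nu)^2,
\end{equation}
where $n_x=n_{x,\uparrow}+n_{x,\downarrow}$ and $\langle x,y\rangle$ runs over all pairs of nearest neighbors. The parameter $\nu$ fixes the density. We define $f$ and $m_*$ as in Section~\ref{sec:model}, with $\cM_L=\frac12\sum_x(n_{x,\uparrow}-n_{x,\downarrow})$. Eisenberg and Lieb \cite{EL} showed that such systems have a fully polarized ground state. At positive temperature we have the following.

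\begin{proposition}\label{prop:bose}
For every $U>0$ there is $\nu_0$ such that the model \eqref{bh} satisfies $m_*(\beta)\geq\nu/3$ for all $\nu\geq\nu_0$ and all $\beta\geq1$.
\end{proposition}

The nodes are now provided by Bose statistics. Fix $0<\tau<1$ and insert the projection onto symmetric wave functions at the times $0$ and $\tau$. Let $\mathsf W$ be the measure on nearest-neighbor paths on a time interval that is given by counting measure on the sequence of sites and Lebesgue measure on the hopping times. A history consists of a finite family of paths on each of $[0,\tau]$ and $[\tau,\beta]$, each family carrying the measure $\sum_j\mathsf W^{\otimes j}/j!$. At every node $(x,0)$ and $(x,\tau)$, as many paths must end as begin. The paths are the edges of $\Gamma(\omega)$. By the Feynman--Kac formula, the weight of a history is
\begin{equation}\label{bw}
\exp\Big(-\frac U2\sum_x\int_0^\beta(n_x(t)-\nu)^2\,dt\Big)\sum_\pi2^{\#\mathrm{cycles}},
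\end{equation}
and the magnetic field is included by coloring the cycles, as in \eqref{rep}. The inequality \eqref{holder} holds as before, also when both modifications of the Hamiltonian are made at once.

For a set $Y$ of sites, let $D_Y$ be the number of hops in $(0,\tau)$ across bonds with an end in $Y$. We write $D_y$ for $D_{\{y\}}$.

\begin{lemma}\label{lem:bose}
There is $C_U$, depending only on $U$, such that for $\nu\geq1$, $\beta\geq1$ and every $Y\subset\Lambda_L$,
\[
\EE\exp\Big(D_Y+\frac U4\sum_{y\in Y}\int_0^\tau(n_y(t)-\nu)^2\,dt\Big)\leq e^{C_U\tau\nu|Y|}.
\]
\end{lemma}

\begin{proof}
Let $H'$ be obtained from \eqref{bh} by multiplying the hopping terms that touch $Y$ by $e$, and by replacing $U/2$ by $U/4$ on $Y$. Let $\langle\,\cdot\,\rangle'$ be its Gibbs state, and let $y$ be a site at which $\Delta=\langle(n_y-\nu)^2\rangle'$ is maximal. Then $\langle n_x\rangle'\leq\nu+\Delta^{1/2}$ for all $x$. The hopping term of a bond $\langle x,x'\rangle$ in \eqref{bh} lies between $\pm(n_x+n_{x'})$.

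We compare the Gibbs state with the state obtained by tracing out the site $y$ and putting it into a pure state with $\lceil\nu\rceil$ particles. In the new state the hopping terms at $y$ have mean zero. By subadditivity, the entropy decreases by at most the entropy of the site $y$, which is at most $\langle n_y\rangle'+1$. The Gibbs variational principle and $\beta\geq1$ give
\[
\frac U4\,\Delta\leq(12e+1)\big(\nu+\Delta^{1/2}\big)+\frac U2+1 .
\]
Hence $\Delta$ is at most a constant times $\nu$. By the Peierls--Bogoliubov inequality,
\[
\ln\frac{\Tr e^{-\beta H'}}{\Tr e^{-\beta H_L}}\leq\beta\,\langle H_L-H'\rangle'\leq C_U\beta\nu|Y|,
\]
and the claim follows from \eqref{holder}.
\end{proof}

We fix $\tau=\min\{1/2,1/(32C_U)\}$. Call a site $y$ \emph{calm} if
\[
D_y\leq\nu/8\qquad\text{and}\qquad\int_0^\tau(n_y(t)-\nu)^2\,dt\leq\tau\nu^2/64 .
\]
At a calm site we have $|n_y(t)-\nu|\leq\nu/4$ throughout $[0,\tau]$, and at least $\nu/2$ paths rest there during this whole interval. Since $D_Y\geq\frac12\sum_{y\in Y}D_y$, Lemma~\ref{lem:bose} shows that, for $\nu\geq\max\{1,16/(U\tau)\}$,
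\begin{equation}\label{calm}
\PP(\text{no site of }Y\text{ is calm})\leq e^{-\nu|Y|/32}.
\end{equation}

Call a bond \emph{thin} if both its ends are calm and, in each of the two directions, fewer than $M$ paths on $[0,\tau]$ start at one end and finish at the other. Suppose that $m$ given bonds without common sites are thin, and that $\nu\tau\geq1$. There are at least $(\nu/2)^{2m}$ ways to select a resting path at each of their $2m$ ends. On each bond, replace the two selected paths by two paths that hop across it once, in opposite directions, at times that differ by at most $1/\nu$. The set of such pairs of times has measure at least $\tau/\nu$.

On each bond, this replacement changes the exponent in \eqref{bw} by at most $2U$, and the sum over wirings by at most a factor $2$. In the new history, the inserted pairs can be identified in at most $M^{2m}$ ways. Therefore
\begin{equation}\label{thin}
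\PP(\text{all }m\text{ bonds are thin})\leq\Big(\frac{8e^{2U}M^2}{\tau\nu}\Big)^m .
\end{equation}

Let $L=b^N+2$ and identify the interior sites of $\Lambda_L$ with $\BB$. Let $G$ be the set of $z$ such that $z$ and its six neighbors are calm and none of the six bonds at $z$ is thin. Let $V_z$ consist of the $14$ nodes above these seven sites. For $\nu\geq2M$ this is a $(14,M)$-frame. We fix $M\geq14^3C$ such that $C(14/M)^{1/2}\leq1/18$.

For each $z\notin G$, one of $13$ events of the types in \eqref{calm} and \eqref{thin} occurs. For the points of a tree, these events involve disjoint sets of sites. As at the end of Section~\ref{sec:el}, it follows that every tree $Y$ satisfies $\PP(Y\cap G=\emptyset)\leq p^{|Y|}$, where $p\to0$ as $\nu\to\infty$. By Lemma~\ref{lem:core}, the core $\cC=\cC(\BB\setminus G)$ has $\EE|\cC|\geq\frac{17}{18}b^{3N}$ for large $\nu$.

For $z\in\cC$, at least $3\nu/4$ edges enter the node $(z,0)$, and each of them is free with probability at most $1/18$. Moreover, $|E_0|\leq28\nu\,b^{2N}$. The argument of Section~\ref{sec:proof} now gives
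\[
m_*(\beta)\geq\frac12\cdot\frac{3\nu}4\cdot\Big(\frac{17}{18}\Big)^2\geq\frac\nu3 .
\]
This proves Proposition~\ref{prop:bose}.\hfill\qed

\end{document}
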